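\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\newtheorem{teor}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title[Non-uniqueness for the Buckley--Leverett system]{Non-uniqueness of entropy solutions for the Buckley--Leverett system with gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that entropy solutions of the two-dimensional Buckley--Leverett system with gravity are not unique. For smooth mobilities satisfying a non-degeneracy condition, which holds for every nonlinear Corey law, we find planar Riemann data that admit a continuum of global solutions besides the rarefaction wave. These solutions are Lipschitz for positive times and conserve every entropy. The medium is homogeneous, gravity is constant, and there are no sources.
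\end{abstract}

\maketitle

\section{Introduction and main results}

\noindent The simultaneous flow of two immiscible incompressible fluids through a porous medium is described, when capillarity is neglected, by the Buckley--Leverett system \cite{BL}. The first fluid fills a fraction $S$ of the pores, and each fluid obeys Darcy's law $\mathbf u_i=-\lambda_i(S)(\nabla p-\varrho_i\mathbf g_0)$, where $\lambda_i$ is its mobility, $\varrho_i$ its density and $\mathbf g_0$ the gravity. Set
$$
\lambda=\lambda_1+\lambda_2,\qquad f_1=\frac{\lambda_1}{\lambda},\qquad f_2=\frac{\lambda_1\lambda_2}{\lambda},\qquad \mathbf g=(\varrho_1-\varrho_2)\mathbf g_0 .
$$
In terms of the total velocity $u=\mathbf u_1+\mathbf u_2$, the system reads
\begin{equation}\label{BL}
\partial_tS+\Div\big(f_1(S)u+f_2(S)\mathbf g\big)=0,\qquad \Div u=0,\qquad \curl\Big(\frac{u}{\lambda(S)}-f_1(S)\mathbf g\Big)=0 .
\end{equation}
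The first equation is a scalar conservation law, so one adds the entropy inequalities
\begin{equation}\label{entropy}
\partial_t\eta(S)+\Div\big(\eta_1(S)u+\eta_2(S)\mathbf g\big)\le 0,\qquad \eta\text{ convex},\quad \eta_i'=\eta'f_i' .
\end{equation}

In one dimension $u$ is prescribed and \eqref{entropy} selects a unique solution \cite{Kr}. In two dimensions $u$ is a nonlocal function of $S$ of order zero, and the well-posedness of \eqref{BL}--\eqref{entropy} has been a long-standing open problem. For the system without gravity, classical solutions exist and are stable for short times \cite{ST}, and conditional convergence results for the vanishing viscosity method were obtained in \cite{LP}. Global entropy solutions have been constructed after regularizing Darcy's law \cite{CKMR,CN}. For the linear stability of planar displacements see \cite{YH}.

Convex integration gives infinitely many weak solutions of the related Muskat problem \cite{CoFG,Sz,CCF,LM}, but \eqref{entropy} is not imposed on them. In fact, \eqref{BL}--\eqref{entropy} with linear mobilities is Otto's relaxation of the Muskat problem \cite{Ot}, and it has been proposed as a way to select one macroscopic evolution. Castro, Faraco and Gebhard \cite{CFG} constructed entropy solutions of this relaxation from analytic interfaces and asked whether they are unique. Their solutions are rarefaction waves, the case in which uniqueness is most expected. For instance, planar rarefaction waves of the isentropic Euler equations are unique among bounded entropy solutions \cite{CC,FK}.

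In this paper we show that uniqueness fails for \eqref{BL}--\eqref{entropy}, and that it fails already for planar rarefaction waves. We work with $(x,y)\in\T\times\R$, $\T=\R/2\pi\mathbb Z$. A \emph{Riemann datum} is a pair $(S^\circ,u^\circ)$ which is constant on each side of $\{y=0\}$ and satisfies the last two equations of \eqref{BL}.

\begin{definition}\label{d:regular}
A regular solution with Riemann datum $(S^\circ,u^\circ)$ is a bounded pair $(S,u)$ that solves \eqref{BL} almost everywhere on $(0,\infty)\times\T\times\R$ and satisfies, for some constant $C$,
$$
S=S^\circ\ \text{ for }|y|\ge Ct,\qquad \|u(t)-u^\circ\|_{L^2}^2\le Ct,\qquad |\partial_tS|+|\nabla S|+|\nabla u|\le \frac Ct .
$$
\end{definition}

By the chain rule, a regular solution satisfies \eqref{entropy} with equality, and it attains its datum strongly. The condition $u-u^\circ\in L^2$ determines $u$ from $S$, so no freedom is hidden in the flow at infinity.

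\begin{teor}\label{t:main}
Let $\mathbf g\neq0$. Let $\lambda_1,\lambda_2$ be smooth and positive near $S_0\in(0,1)$, and assume that
\begin{equation}\label{ND}
\lambda_1'\lambda_2-\lambda_1\lambda_2'\neq0,\qquad \lambda_1\lambda_1'\lambda_2''+\lambda_2\lambda_2'\lambda_1''\neq0\qquad\text{at }S_0 .
\end{equation}
Then there are Cartesian coordinates $(x,y)$ and, for every small $a>0$, a Riemann datum with $S^\circ=S_0+a\sgn y$ which has a continuum of regular solutions. One of them is a planar rarefaction wave. The others differ from it on every time interval $(0,T)$.
\end{teor}

\begin{remark}
For the Corey laws $\lambda_1=S^{n_1}/\mu_1$, $\lambda_2=(1-S)^{n_2}/\mu_2$ with $n_1,n_2\ge1$, condition \eqref{ND} reduces to $(n_1-1)\mu_1S_0^{-n_1-1}\neq(n_2-1)\mu_2(1-S_0)^{-n_2-1}$. Unless $n_1=n_2=1$, it holds for all viscosities and all $S_0$ with at most one exception. Theorem \ref{t:main} does not cover linear mobilities, which is the case of \cite{CFG}, nor the case $\mathbf g=0$. The inclination of the interface and the velocity $u^\circ$ are chosen in the proof.
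\end{remark}

We deduce Theorem \ref{t:main} from a result for the rescaled system
\begin{equation}\label{norm}
\e\partial_t\rho+\big(\varphi(\rho)v+(b(\rho),\e d(\rho))\big)\cdot\nabla\rho=0,\qquad \Div v=0,\qquad \curl\big(\mu(\rho)v-\mathbf E(\rho)\big)=0,
\end{equation}
where $\rho$ takes values in $I=[-1,1]$. The datum is $\rho^\circ=\sgn y$, $v^\circ=(E_1(\rho^\circ)/\mu(\rho^\circ),0)$, and regular solutions are defined as above. We denote by $\kappa$ the distance in $C^2(I)$ from the coefficients $(\varphi,b,d,\mu,\mathbf E)$ to the model coefficients
\begin{equation}\label{model}
\varphi=\mu=1,\qquad b(\rho)=-\rho,\qquad d(\rho)=\rho,\qquad \mathbf E(\rho)=(2\rho,2\e\rho).
\end{equation}

\begin{teor}\label{t:model}
For every sufficiently small $\e>0$ there exists $\kappa_\e>0$ such that, if $\kappa\le\kappa_\e$, then \eqref{norm} has a continuum of regular solutions which differ from the rarefaction wave $y=t\,d(\rho)$ on every interval $(0,T)$.
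\end{teor}

The choice \eqref{model} makes the linearization about the rarefaction wave explicit. It splits into a free transport equation and a $2\times2$ system with the dispersion relation of Rayleigh's shear layer \cite{Ra}. A perturbation of frequency $k$ grows by a factor $G=e^{c/\e}$ until $tk\approx0.64$, and then it decays. The linear problem is thus uniquely solvable. However, two waves of nearby frequencies create a wave of much lower frequency, which is amplified in turn. We show that this process can start from infinite frequency at $t=0$ while the perturbation stays of relative size about $G^{-1/2}$.

Transfer from high to low frequencies was used for norm inflation in the Navier--Stokes equations in \cite{BP}, and lacunary inverse cascades were used for non-uniqueness in \cite{CP,CDP}. In those works viscosity removes the high frequencies. Here there is no dissipation, the equation is quasilinear, and the cascade is sustained by the transient instability. We describe the solution through its level sets, as in \cite{CFG}. We use norms weighted by functions of $tk$, with time as a semiclassical parameter, a technique developed for the Muskat mixing zone in \cite{CCF,ACF}.

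In Section \ref{s:spaces} we derive the equation for the level sets and define the function spaces. Section \ref{s:comm} contains the nonlinear estimates and Section \ref{s:linear} the linear ones. In Section \ref{s:quad} we invert the quadratic interaction, and in Section \ref{s:proof} we prove the two theorems.

\section{Level sets and function spaces}\label{s:spaces}

Constants $C,c>0$ do not depend on $\e$ or $t$. We write $A\lesssim B$ for $A\le C\e^{-C}B$, since powers of $\e$ will be negligible compared with $G$. We set $\jp z=1+|z|$ and $D=-i\partial_x$.

\subsection{The equation for the level sets}
We look for $\rho$ such that
$$
\rho\big(t,x,Y(t,x,s)\big)=s,\qquad Y=t\,d(s)+h(t,x,s),\qquad s\in I,
$$
with $\rho=1$ above these curves and $\rho=-1$ below them. Write $v=(-\psi_y,\psi_x)$, $\Psi=\psi(x,Y)$ and $U=v(x,Y)$. Then $\Psi_x=U_2-U_1h_x$ and $\Psi_s=-U_1Y_s$. If $Y_s>0$, the first equation of \eqref{norm} is equivalent to
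\begin{equation}\label{level}
\e\partial_th=\varphi(s)U_2-\big(\varphi(s)U_1+b(s)\big)h_x=\partial_x\mathcal F(h),\qquad \mathcal F(h)=\varphi\Psi-bh .
\end{equation}
The rarefaction wave is $h=0$. Our goal is a nonzero solution of \eqref{level} with $h=O(t)$ and zero mean in $x$.

\subsection{Semiclassical H\"older spaces}
Fix a smooth $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For $j\ge0$ let
$$
\Delta_j=\chi(2^{1-j}D)-\chi(2^{-j}D),\qquad z_j=2^jt .
$$
The block $\Delta_j$ selects positive frequencies in $[2^{j-1},2^{j+1}]$, and a real function of zero mean equals $2\re\sum_j\Delta_jh$. All other Fourier multipliers that we specify for $k>0$ are extended to $k<0$ by complex conjugation and to $k=0$ by zero.

\begin{definition}
For real functions $h(t,x,s)$, $F(t,x,s)$, $\zeta(x)$ of zero mean in $x$, we set
\begin{gather*}
\|h\|_{\X^\gamma}=\sup_{t>0,\,j\ge0}\ \frac{\jp{z_j}^{2+\gamma}}{t\,z_j}\sum_{n=0}^2\jp{z_j}^{-n}\|\partial_s^n\Delta_jh(t)\|_{L^\infty(\T\times I)},\\
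\|F\|_{\Y^\gamma}=\|tF\|_{\X^\gamma},\qquad \|\zeta\|_{\Z}=\sup_{j\ge0}2^j\|\Delta_j\zeta\|_{L^\infty}.
\end{gather*}
We write $h_n\rightharpoonup h$ in one of these spaces if the sequence is bounded and, for each $t$, every Fourier coefficient converges uniformly in $s$.
\end{definition}

At a fixed time we may pass to \emph{unit scale}, replacing $h$ by $t^{-1}h(t,tx,s)$ and $U$ by $U(t,tx,s)$. Then $Y=d(s)+h$, the period is $2\pi/t$, and $\Delta_j$ localizes at frequency $z_j$. At unit scale we denote by $\|\cdot\|_\sigma$ the norm of $\mathcal C^\sigma=L^\infty_s(C^\sigma_x)$, where $C^\sigma=B^\sigma_{\infty,\infty}$, and we put
$$
[w]_\sigma=\sup_j\,\jp{z_j}^\sigma\|\Delta_jw\|_{L^\infty}\le C\|w\|_\sigma .
$$
This seminorm ignores functions of $s$ alone. The factor $z_j$ in the definition of $\X^\gamma$ makes the low blocks summable. Hence, for $0<\gamma<1$,
\begin{equation}\label{embed}
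\|h\|_{1+\gamma}+\|h_s\|_\gamma+\|h_{ss}\|_{\gamma-1}\le C\|h\|_{\X^\gamma}.
\end{equation}
For a real velocity $V(t,x,s)$, continuous in $(x,s)$, we set $|V|_\gamma=\sup_t\|V(t,t\,\cdot,\cdot)\|_{1+\gamma}$.

\section{Elliptic and commutator estimates}\label{s:comm}

Throughout this section $0<\gamma<1$.

\subsection{Preliminary lemmas}

\begin{lemma}\label{l:mult}
Let $M(k)$ be a $C^2$ function on $[2^{j-1},2^{j+1}]$ with values in the bounded operators between two Banach spaces. Then
$$
\|M(D)\Delta_jw\|_{L^\infty_x}\le C\max_{n\le2}\sup_k\|(k\partial_k)^nM(k)\|\ \|\Delta_jw\|_{L^\infty_x}.
$$
In particular, for $M(k)=e^{-tk\tau}$ with $\tau\ge0$, the constant is at most $Ce^{-z_j\tau/4}$.
\end{lemma}

\begin{proof}
Extend $M$ to a $C^2$ function supported in $[2^{j-2},2^{j+2}]$ with comparable bounds. Its inverse Fourier transform is at most $C2^j\jp{2^jx}^{-2}$ times these bounds.
\end{proof}

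\begin{lemma}\label{l:comm}
Let $\Delta=\phi(D/\Lambda)$ with $\phi\in C_c^\infty(0,\infty)$ and $\Lambda\ge1$. For $\sigma\in\{\gamma-1,\gamma\}$,
$$
\|\partial_x\Delta(Vw)-V\partial_x\Delta w\|_{L^\infty}\le C\Lambda^{-\sigma}\|V\|_{C^{1+\gamma}}\|w\|_{C^\sigma}.
$$
\end{lemma}

\begin{proof}
This is the usual paraproduct argument, see \cite[Ch.~2]{BCD}. Let both norms be one, and split $w$ into frequencies much smaller than, comparable to, and much larger than $\Lambda$. The middle part is $O(\Lambda^{-\sigma})$. The commutator acts on it with kernel $K(x-x')(V(x')-V(x))$, where $\int|xK(x)|dx\le C$. The other two parts are annihilated by $\Delta$. The low part is $O(\Lambda^{\gamma-\sigma})$ and meets only the frequencies of $V$ comparable to $\Lambda$, so it contributes $C\Lambda\cdot\Lambda^{-1-\gamma}\Lambda^{\gamma-\sigma}$. The high part contributes $C\Lambda\sum_{2^i\ge\Lambda}2^{-i(1+\gamma+\sigma)}\le C\Lambda^{-\gamma-\sigma}$.
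\end{proof}

The following change of unknown will diagonalize the transport part of the equation. For a mode $k>0$, with $z=tk$, let $\mathcal Rh=(\Omega,B_+,B_-)$, where
$$
\Omega=h_{ss}-z^2h,\qquad B_\pm=(zh\pm h_s)|_{s=\pm1}.
$$
Its inverse is
\begin{equation}\label{inverse}
h(s)=\frac1{2z}\Big(B_+e^{-z(1-s)}+B_-e^{-z(1+s)}-\int_Ie^{-z|s-s'|}\Omega(s')\,ds'\Big).
\end{equation}
By Lemma \ref{l:mult}, for $z_j\ge1$ we have, with absolute constants,
\begin{equation}\label{equiv}
\sum_{n=0}^2z_j^{-n}\|\partial_s^n\Delta_jh\|_{L^\infty}\sim z_j^{-2}\|\Delta_j\Omega\|_{L^\infty}+z_j^{-1}\max_\pm\|\Delta_jB_\pm\|_{L^\infty}.
\end{equation}
We define the high-frequency transport operator
$$
T_Vh=\mathcal R^{-1}\chi(\e tD)\,\partial_x\big(V\Omega,\ V|_{s=1}B_+,\ V|_{s=-1}B_-\big).
$$
If $h\in\X^\gamma$, then $\mathcal Rh$ is bounded in $\mathcal C^{\gamma-1}\times C^\gamma\times C^\gamma$ at unit scale. Lemma \ref{l:comm} and \eqref{equiv} give
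\begin{equation}\label{Tbound}
\|T_Vh\|_{\Y^{\gamma-1}}\le C|V|_\gamma\|h\|_{\X^\gamma}.
\end{equation}

\subsection{The velocity}

\begin{lemma}\label{l:elliptic}
At unit scale, assume that $\kappa+\|h\|_{1+\gamma}+\|h_s\|_\gamma\le c$. Then the last two equations of \eqref{norm} have a solution such that $\|v-v^\circ\|_{L^2}^2$ is at most $C$ times the period, $|v|+|\nabla v|\le C$, and
$$
[\Psi]_{1+\gamma}+\|\nabla\Psi\|_\gamma+\|U\|_\gamma+\|\nabla U\|_\gamma\le C,\qquad \nabla=(\partial_x,\partial_s).
$$
Moreover, $\Psi$ and $U$ are power series in $h$ and in the deviation of the coefficients from \eqref{model}. These series converge in the above norms, uniformly with respect to the period.
\end{lemma}

\begin{proof}
Write $Y=s+\theta$ and extend $\theta$ by $(2-|s|)_+\theta(x,\pm1)$ for $\pm s\ge1$. Extend $\mu(s)$ and $\mathbf E(s)$ by their values at $\pm1$. Let $\bar\mu=\mu(\sgn s)$, and put $\Psi=\bar\Psi+\tilde\Psi$ with $\bar\Psi'(s)=-E_1/\mu$. In the variables $(x,s)$, the equation $\Div(\mu\nabla\psi+(-E_2,E_1))=0$ becomes
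\begin{equation}\label{divform}
\Div(\bar\mu\nabla\tilde\Psi)=-\Div\big((\mu\mathbf A-\bar\mu)\nabla\tilde\Psi+\mathbf F\big),
\end{equation}
where
$$
\mathbf A=\begin{pmatrix}1+\theta_s&-\theta_x\\-\theta_x&\frac{1+\theta_x^2}{1+\theta_s}\end{pmatrix},\qquad
\mathbf F=\Big(E_1\theta_x-E_2\theta_s,\ E_2\theta_x+E_1\frac{\theta_s-\theta_x^2}{1+\theta_s}\Big).
$$
Both $\mu\mathbf A-\bar\mu$ and $\mathbf F$ are supported in $|s|\le2$ and are small in the algebra $\mathcal C^\gamma$.

On the mode $k>0$, the Green function of $\Div(\bar\mu\nabla\,\cdot)$ is
$$
-\frac1{2k\bar\mu(s')}\Big(e^{-k|s-s'|}+\frac{\mu(1)-\mu(-1)}{\mu(1)+\mu(-1)}\sgn(s')\,e^{-k(|s|+|s'|)}\Big).
$$
Let $\Div(\bar\mu\nabla w)=\Div\mathbf H$ with $\mathbf H$ supported in $|s|\le2$ and $\nabla w\in L^2$. Then $\nabla w-(0,H_2/\bar\mu)$ has zero mean in $x$. By Lemma \ref{l:mult}, its $j$-th block is bounded by
$$
C\int_{-2}^2z_je^{-z_j|s-s'|/4}ds'\,\|\Delta_j\mathbf H\|_{L^\infty}\le C\min(1,z_j)\|\Delta_j\mathbf H\|_{L^\infty}.
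$$
Hence $[w]_{1+\gamma}+\|\nabla w\|_\gamma\le C\|\mathbf H\|_\gamma$, and also $\|\nabla w\|_{L^2}\le C\|\mathbf H\|_{L^2}$. A Neumann series now solves \eqref{divform}. This proves the claims on $\Psi$, on $v-v^\circ$, and on $U=(-\Psi_s/Y_s,\Psi_x-Y_x\Psi_s/Y_s)$ in $\mathcal C^\gamma$.

It remains to gain one derivative for $U$. We have $\curl v=J_2\rho_x-J_1\rho_y$ with $\mathbf J=(\mathbf E'-\mu'v)/\mu$. This is bounded and compactly supported, so $\nabla v$ and $\nabla U$ belong to $L^2$. In the variables $(x,s)$,
$$
(\Div U,\curl U)=\mathbf C\,\nabla U-\big(0,\ \mathbf 1_I(s)(J_1+J_2Y_x)/Y_s\big),
$$
where $\mathbf C$ is a rational function of $\nabla\theta$ vanishing at $0$. The operator $(\Div U,\curl U)\mapsto\nabla U$ consists of double Riesz transforms. It is bounded on $L^2$ and, by the previous estimate with $\bar\mu=1$, on functions of $\mathcal C^\gamma$ supported in $|s|\le2$. The Neumann series for $\nabla U$ therefore converges in both spaces. We have used only products, reciprocals and Neumann series in a Banach algebra, which proves the last assertion.
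\end{proof}

Define the operators
$$
K_zh=\int_Ie^{-z|s-s'|}h(s')\,ds',\qquad \tilde K_zh=\int_I\sgn(s-s')e^{-z|s-s'|}h(s')\,ds',
$$
and put
$$
A(z)=-is+i\tilde K_z-\e K_z,\qquad M_z=K_z+i\e\tilde K_z .
$$

\begin{lemma}\label{l:taylor}
For the coefficients \eqref{model}, the linear and quadratic parts of $\partial_x\mathcal F(h)$ are
$$
Lh=DA(tD)h,\qquad N_2(h,h)=\partial_x\big(\tfrac12\mathcal M(h^2)-h\,\mathcal Mh\big),\qquad \mathcal M=DM_{tD}.
$$
\end{lemma}

\begin{proof}
In this case $\mathcal F=\Psi+sh$ and $\Delta\psi=2\e\rho_x-2\rho_y$. Let $\mathsf G$ be the Green function of the Laplacian on $\T\times\R$, with symbol $-e^{-|k||y|}/(2|k|)$ for $k\ne0$ and $|y|/2$ for $k=0$. Then
$$
\Psi(x,s)=-2\iint\mathsf G\big(x-x',t(s-s')+h-h'\big)(1+\e h'_x)\,dx'ds',
$$
where $h=h(x,s)$ and $h'=h(x',s')$. As $h$ is Lipschitz, we can expand under the integral sign. The terms of order one and two are
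$$
-2\iint\big(\mathsf G_y\,(h-h')+\e\mathsf G\,h_x'\big),\qquad -\iint\big(\mathsf G_{yy}\,(h-h')^2+2\e\mathsf G_y\,(h-h')h_x'\big).
$$
We integrate first in $x'$. For $y\neq0$, the symbols of $\mathsf G_y$ and $\mathsf G_{yy}$ are $\frac12\sgn(y)e^{-|k||y|}$ and $-\frac12|k|e^{-|k||y|}$. The two terms become $(-2s+\tilde K_{tD}+i\e K_{tD})h$ and $\frac12\mathcal M(h^2)-h\mathcal Mh$.
\end{proof}

For general coefficients we keep the same $L$ and the same symmetric bilinear form $N_2$, and we write \eqref{level} as
\begin{equation}\label{main}
\e\partial_th=Lh+N(h).
\end{equation}
The remainder $N$ loses one derivative, but only through a transport term.

\begin{prop}\label{p:nonlinear}
Write $\|\cdot\|=\|\cdot\|_{\X^\gamma}$. Let $\|h\|+\kappa\le c$ and $V=V(h)=\varphi U_1+b-s$. Then
\begin{gather}
\|N_2(h_1,h_2)\|_{\Y^{\gamma-1}}\le C\|h_1\|\|h_2\|,\qquad \|N(h)-N_2(h,h)\|_{\Y^{\gamma-1}}\le C(\|h\|^2+\kappa)\|h\|,\label{N1}\\
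|V|_\gamma\le C(\|h\|+\kappa),\qquad \|N(h)+T_Vh\|_{\Y^\gamma}\lesssim(\|h\|+\kappa)\|h\|.\label{N2}
\end{gather}
\end{prop}

\begin{proof}
We work at unit scale. For $h=0$ and $\kappa=0$ we have $U_1=2s$ and $V=0$, so the bound on $V$ follows from Lemma \ref{l:elliptic}. Let $\partial$ be one of $\partial_x,\partial_s,\partial_s^2$, and let $\sigma=\gamma,\gamma,\gamma-1$ respectively. The formulas for $\Psi_x$ and $\Psi_s$ give
\begin{equation}\label{structure}
\partial\mathcal F=-(s+V)\partial h+R_\partial,
\end{equation}
with
$$
R_{\partial_x}=\varphi U_2,\qquad R_{\partial_s}=\varphi'\Psi-\varphi d'U_1-b'h,\qquad R_{\partial_s^2}=-(1+V_s)h_s+\partial_sR_{\partial_s}.
$$
The product $Vh_{ss}$ is defined because $C^{1+\gamma}$ multiplies $C^{\gamma-1}$, and the Leibniz rule used for it follows by mollifying $h_s$ in $x$. By Lemma \ref{l:elliptic}, $R_\partial$ is a convergent power series for the seminorm $[\cdot]_{1+\sigma}$. By \eqref{embed}, $\partial_s^n\mathcal F$ is then a convergent power series for $[\cdot]_{1+\gamma-n}$, $n=0,1,2$. These three seminorms control $\partial_x\mathcal F$ in $\Y^{\gamma-1}$. Since nothing depends on $x$ when $h=0$, Taylor's formula gives \eqref{N1}.

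The blocks with $z_j\le4/\e$ in \eqref{N2} are covered by \eqref{N1} and \eqref{Tbound}. For the others, subtract from \eqref{structure} its linear part at $\kappa=0$:
$$
\partial N=-\partial_x(V\partial h)+\partial_x\tilde R_\partial,\qquad [\tilde R_\partial]_{1+\sigma}\le C\Theta,\qquad\Theta=(\|h\|+\kappa)\|h\| .
$$
By Lemma \ref{l:comm}, $\Delta\partial N+V\partial_x\Delta\partial h=O(\Theta z_j^{-\sigma})$ for every $\Delta=\phi(D/z_j)$ as in that lemma. The operators $D\Delta_j$ and $z_j^{-1}D^2\Delta_j$ have the form $\Delta\partial_x$. Therefore
$$
\Delta_j\mathcal RN+V\partial_x\Delta_j\mathcal Rh=O\big(\Theta z_j^{1-\gamma},\ \Theta z_j^{-\gamma},\ \Theta z_j^{-\gamma}\big).
$$
Since $\chi(\e tD)\Delta_j=\Delta_j$, Lemma \ref{l:comm} gives the same bound for $\Delta_j\mathcal RT_Vh-V\partial_x\Delta_j\mathcal Rh$. We add the two estimates and use \eqref{equiv}.
\end{proof}

\section{Semiclassical estimates for the linearized equation}\label{s:linear}

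\subsection{The evolution of one mode}
In the variable $z=tk$, the equation $\e\partial_th=Lh$ becomes
\begin{equation}\label{mode}
\e\partial_zh=A(z)h .
\end{equation}
Let $\mathcal U(z,z')$ be its propagator on $W=W^{2,\infty}(I;\mathbb C)$. The operators $A(z)$ and $M_z$ on $W$ are smooth in $z\ge0$, with polynomially bounded derivatives. Set
$$
\phi_1=\cosh zs,\qquad \phi_2=\frac{\sinh zs}z,\qquad P(z)=\frac{2z-1+e^{-2z}}{2z^2},\qquad Q(z)=\frac{1+e^{-2z}}2-z .
$$
Then $P>0$ and $P(0)=Q(0)=1$. The function $Q$ is decreasing and has a simple zero $z_*\in(\frac12,1)$.

\begin{lemma}\label{l:algebra}
Let $h$ solve \eqref{mode}, and let $\y=(\alpha,\beta)=(h,-ih_s)|_{s=0}$. Then
\begin{gather}
\e\partial_z\Omega=-is\,\Omega,\label{Om}\\
\e\partial_zB_\pm=\mp iB_\pm+\frac{\e\pm i}{2z}\Big(B_\pm+e^{-2z}B_\mp-\int_Ie^{-z(1\mp s)}\Omega\,ds\Big),\label{B}\\
\e\partial_z\y=\begin{pmatrix}-\e(2-zP)&P\\Q&-\e zP\end{pmatrix}\y+O(\|\Omega\|_{L^\infty}),\label{y}
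\end{gather}
where the last error is uniform for bounded $z$.
\end{lemma}

\begin{proof}
Write $A=-is+A_1$ with $A_1=(i-\e)I_+-(i+\e)I_-$ and $I_\pm=\frac12(K_z\pm\tilde K_z)$. We have $(z\pm\partial_s)I_\pm h=h$, and $I_\pm h=0$ at $s=\mp1$. Hence
$$
(\partial_s^2-z^2)A_1h=2ih_s+2\e zh,\qquad (z\pm\partial_s)A_1h=\pm2ih\quad\text{at }s=\pm1 .
$$
In the equation for $\Omega$, the first expression cancels the term $-2ih_s$ coming from $-ish$ and the term $-2\e zh$ coming from $\partial_z(z^2)$. This proves \eqref{Om}. The second gives $\e\partial_zB_\pm=\mp iB_\pm+(\e\pm i)h(\pm1)$, which is \eqref{B} by \eqref{inverse}.

Finally, $h=\alpha\phi_1+i\beta\phi_2+\int_0^s\phi_2(s-s')\Omega(s')ds'$. When $\Omega=0$ we find $2I_\pm h(0)=(2-zP)\alpha\mp iP\beta$. We evaluate \eqref{mode} and its $s$-derivative at $s=0$, using $\partial_sA_1=2i-z(i-\e)I_+-z(i+\e)I_-$ and $Q=1-2z+z^2P$. This gives \eqref{y}.
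\end{proof}

When $\Omega=0$, the substitution $\alpha=e^{-z}\sqrt P\,w$ turns \eqref{y} into $w''=(\e^{-2}PQ+p_0)w$, with $p_0$ smooth, real and independent of $\e$. We use the classical theorem on simple turning points \cite[Ch.~11, Thm.~3.1]{Ol}. Let $\mathfrak z$ be the smooth decreasing function with $\mathfrak z\,\mathfrak z'^2=PQ$ and $\mathfrak z(z_*)=0$, and let $X=\e^{-2/3}\mathfrak z$. On each compact interval $[0,Z]$ there are real solutions $|\mathfrak z'|^{-1/2}(\mathrm{Ai}(X)+e_+)$ and $|\mathfrak z'|^{-1/2}(\mathrm{Bi}(X)+e_-)$ with
$$
|e_\pm|+\jp X^{-1/2}|\partial_Xe_\pm|\le C\e\jp X^{-1/4}\exp\big(\mp\tfrac23X_+^{3/2}\big).
$$
The error $e_+$ has zero Cauchy data at $z=0$, so the first solution does not depend on $Z$. For the second one we take $Z=2$.

Multiply both solutions by $\sqrt\pi\,\e^{-1/6}$, and call $\y^\pm=(\alpha^\pm,\beta^\pm)$ the resulting solutions of \eqref{y}. Put
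$$
m(z)=\exp\Big(-\frac1\e\int_z^\infty\sqrt{(PQ)_+}\Big),\qquad G=\frac1{m(0)} .
$$
The function $m$ is nondecreasing and equals $1$ for $z\ge z_*$. The asymptotics of the Airy functions give, on compact intervals,
\begin{equation}\label{airy}
|\y^\pm(z)|\le C\,m(z)^{\pm1}\big(|z-z_*|+\e^{2/3}\big)^{-1/4},\qquad \det(\y^+,\y^-)=-(1+o(1))e^{-2z}
\end{equation}
as $\e\to0$. They also give, locally uniformly in $\tau\ge0$ and in $z>z_*$,
\begin{align}
\y^-(\e\tau)&=Ge^{-\tau}\big((1,-1)+o(1)\big),\label{early}\\
\y^+(z)&=e^{-z}\big(|P/Q|^{1/4}\cos\vartheta,\ -|Q/P|^{1/4}\sin\vartheta\big)+o(1),\qquad \vartheta=\frac1\e\int_{z_*}^z\sqrt{|PQ|}-\frac\pi4 .\label{late}
\end{align}
The growing solution of \eqref{mode} is $\Phi(z)=\alpha^+\phi_1+i\beta^+\phi_2$.

\begin{lemma}\label{l:large}
For $1\le z'\le z$ we have $\|\mathcal U(z,z')\|\lesssim z^C$. Moreover, $\|\partial_s^n\Phi(z)\|_{L^\infty}\le Cz^{n-1/2}$ for $z\ge1$ and $n\le2$.
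\end{lemma}

\begin{proof}
Write $B_\pm=b_1\pm ib_2$. If $\Omega=0$, then \eqref{B} reads
$$
\e b_1'=zP\,b_2+\e\frac{1+e^{-2z}}{2z}b_1,\qquad \e b_2'=\frac Qz\,b_1+\e\frac{1-e^{-2z}}{2z}b_2 .
$$
Let $\mathcal E=\frac{|Q|}{z^2P}|b_1|^2+|b_2|^2$, and note that $\frac{|Q|}{z^2P}=\frac{2z-1-e^{-2z}}{2z-1+e^{-2z}}$. The terms of order $\e^{-1}$ cancel in $\mathcal E'$, so $\mathcal E'\le(z^{-1}+Ce^{-2z})\mathcal E$. Thus $|B(z)|\le C(z/z')^{1/2}|B(z')|$, and \eqref{inverse} gives the bound on $\Phi$. In general $|\Omega|$ is conserved, and the first claim follows from Duhamel's formula.
\end{proof}

We next measure the growing component of an arbitrary solution. Given $z'\in[0,2]$ and $h\in W$, write the vector $\y(z)$ of the solution $\mathcal U(z,z')h$ as $c_+(z)\y^++c_-(z)\y^-$, and define
$$
\Xi(z')h=c_+(2),\qquad\qquad \Xi_0h=\int_I\frac{h(s)}{(1+is)^3}\,ds .
$$
Notice that $\Xi(z')=\Xi(2)\,\mathcal U(2,z')$.

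\begin{lemma}\label{l:dich}
For $0\le z'\le z\le2$,
$$
\|\Xi(z')\|\lesssim m(z')^{-1},\qquad \|\mathcal U(z,z')-\Phi(z)\Xi(z')\|\lesssim1 .
$$
For $z'\le\frac12$ we have $\|\Xi(z')\|\le CGe^{-cz'/\e}$. Finally, $G^{-1}\Xi(\e\tau)\to2e^{-\tau}\Xi_0$ in the norm of $W^*$ as $\e\to0$, locally uniformly in $\tau\ge0$.
\end{lemma}

\begin{proof}
Let $\|h\|_W=1$. By \eqref{Om}, $|\Omega|\le C$. By \eqref{y} and \eqref{airy},
$$
|c_\pm(z')|\le C|\y^\mp(z')|,\qquad |\partial_zc_\pm|\le C\e^{-1}|\y^\mp| .
$$
As $m$ is nondecreasing, we get $|c_-(z)|\lesssim m(z)$, $|c_+(2)-c_+(z)|\lesssim m(z)^{-1}$ and $|c_+(2)|\lesssim m(z')^{-1}$. This proves the first two bounds. For $z\le\frac12$ we have $\e^{-1}\int_z^2|\y^-|\le C/m(z)\le CGe^{-cz/\e}$, which gives the third. It also gives $c_+(2)=c_+(\e T)+O(Ge^{-cT})$ for fixed $T$.

Let $A_0=-is+i\tilde K_0$. For fixed $T\ge\tau$ we have $\mathcal U(\e T,\e\tau)\to e^{(T-\tau)A_0}$ in norm. By \eqref{early}, $G^{-1}c_+(\e T)\to e^{-T}(\alpha+\beta)$, where $(\alpha,\beta)$ is the vector of $e^{(T-\tau)A_0}h$. Along the flow of $A_0$, the computation of Lemma \ref{l:algebra} shows that $|h_{ss}|$ is conserved, $\dot\alpha=\beta+O(1)$ and $\dot\beta=\alpha+O(1)$. So $\alpha-\beta$ stays bounded, and
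$$
e^{(T-\tau)A_0}h=\tfrac12(\alpha+\beta)(1+is)+O(1).
$$
The identity $i\int_I\sgn(s'-s)(1+is')^{-3}ds'=(1+is)^{-2}$ shows that $\Xi_0A_0=\Xi_0$. Also $\Xi_0(1+is)=1$. Applying $\Xi_0$, we obtain $\alpha+\beta=2e^{T-\tau}\Xi_0h+O(1)$. We conclude by letting $T\to\infty$.
\end{proof}

\subsection{Estimates on the spaces $\X^\gamma$}
Define, mode by mode,
\begin{gather*}
\mathcal KF(t)=\frac1\e\int_0^t\mathcal U(tD,t'D)F(t')\,dt',\qquad \ell F=\frac1\e\int_0^\infty\big(1-\chi(t'D)\big)\Xi(t'D)F(t')\,dt',\\
\mathcal S\zeta(t)=\chi(tD/\e)\Phi(tD)\zeta,\qquad \mathcal K_0=\mathcal K-\mathcal S\ell .
\end{gather*}
Thus $\mathcal KF$ solves $\e\partial_th=Lh+F$ with zero datum. We will see that all of its exponential growth is contained in $\ell F$. We first record a continuity property.

\begin{lemma}\label{l:weak}
Along a sequence converging in the sense of $\rightharpoonup$, the Fourier coefficients of the images under $\mathcal S$, $\ell$ and $\mathcal K_0$ converge, for each $t$ and uniformly in $s$. Let $0<\gamma<1$ and $h_n\rightharpoonup h$ in $\X^\gamma$.
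\begin{itemize}
\item If $|V_n|_\gamma$ is bounded and $V_n(t)\to V(t)$ uniformly for each $t$, then $T_{V_n}h_n\rightharpoonup T_Vh$ in $\Y^{\gamma-1}$.
\item If $\|h_n\|_{\X^\gamma}+\kappa\le c$, then $V(h_n)\to V(h)$ uniformly for each $t$, and $N(h_n)\rightharpoonup N(h)$ in $\Y^{\gamma-1}$. The same convergence holds for $N_2$.
\end{itemize}
\end{lemma}

\begin{proof}
A sequence that is bounded in $W$ and converges uniformly also converges in $C^1(I)$, and its second derivatives converge weakly-$*$. Since $\mathcal U$ is bounded on $C(I)$ and on $W$, the first claim follows by dominated convergence.

In a fixed Fourier coefficient of $V_n\mathcal Rh_n$, the blocks of $h_n$ beyond the $j$-th contribute $O(2^{-2\gamma j})$, uniformly in $n$. The remaining part converges weakly-$*$ in $s$, and \eqref{inverse} turns this into uniform convergence. Finally, for each $t$ we have $h_n\to h$ in $\mathcal C^{1+\gamma/2}$ and $\partial_sh_n\to h_s$ in $\mathcal C^{\gamma/2}$. The last claim follows from Lemma \ref{l:elliptic} with exponent $\gamma/2$.
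\end{proof}

\begin{prop}\label{p:linear}
Let $-1<\gamma<\frac12$. Then
$$
\|\mathcal S\zeta\|_{\X^\gamma}\lesssim\|\zeta\|_\Z,\qquad \|\mathcal K_0F\|_{\X^\gamma}\lesssim\|F\|_{\Y^\gamma},\qquad \|\ell F\|_\Z\lesssim G\|F\|_{\Y^\gamma}.
$$
If moreover $\gamma>0$ and $|V|_\gamma\le\e^{C}$ with $C$ large enough, then the equation
\begin{equation}\label{lin}
h=\mathcal S\zeta+\mathcal K_0(F-T_Vh)
\end{equation}
has a unique solution in $\X^\gamma$, and $\|h\|_{\X^\gamma}\lesssim\|\zeta\|_\Z+\|F\|_{\Y^\gamma}$.
\end{prop}

\begin{proof}
Let $h$ satisfy \eqref{lin}, and set $\Theta=\|\zeta\|_\Z+\|F\|_{\Y^\gamma}+|V|_\gamma\|h\|_{\X^\gamma}$, omitting the last term if $V=0$. We first prove that $\|h\|_{\X^\gamma}\lesssim\Theta$. This gives the bounds on $\mathcal S$ and $\mathcal K_0$, as well as uniqueness and the estimate for \eqref{lin}.

\emph{Blocks with $z_j\le4/\e$.} The kernel of $\e\mathcal K_0$ is
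$$
\mathbf 1_{z'<z}\,\mathcal U(z,z')-\chi(z/\e)\big(1-\chi(z')\big)\Phi(z)\Xi(z'),\qquad z=tk,\quad z'=t'k .
$$
Its norm is $\lesssim1$ for $z\le8/\e$, for the following reasons.
\begin{itemize}
\item If $z<z'$, use $m(z)\le m(z')$.
\item If $1\le z'\le z$, each term is $\lesssim1$ by Lemmas \ref{l:large} and \ref{l:dich}.
\item If $z'\le\min(1,z)$, use Lemma \ref{l:dich}, composed with $\mathcal U(z,2)$ when $z>2$. Where $\chi(z/\e)\ne1$, use also $m(z)\le Cm(z')$.
\end{itemize}
Both $\mathcal U$ and $\Phi\,\Xi$ solve \eqref{mode} in $z$ and the adjoint equation in $z'$. So two derivatives $k\partial_k$ cost only powers of $\e$, and Lemma \ref{l:mult} applies.

The kernel vanishes for $z'>\max(z,2)$. With \eqref{Tbound} we obtain $\|\Delta_jh(t)\|_{L^\infty_xW}\lesssim2^{-j}\Theta$, which is the required bound when $\e/2\le z_j\le4/\e$. If $z_j\le\e/2$, then $\Delta_j\mathcal S=0$ and only $t'<t$ contributes, so the bound improves to $tz_j\Theta$. The estimate for $\ell$ follows in the same way from $\|\Xi\|\lesssim G$.

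\emph{Blocks with $z_j\ge4/\e$.} Here $\e\partial_t\Delta_jh=\Delta_j(Lh+F-T_Vh)$. Let $(\Omega_j,B_{+,j},B_{-,j})=\Delta_j\mathcal Rh$. By \eqref{Om} and Lemma \ref{l:comm},
$$
\big(\e\partial_t+(s+V)\partial_x\big)\Omega_j=O(\Theta z_j^{1-\gamma}).
$$
We integrate along characteristics from the time when $z_j=4/\e$, and get $\|\Omega_j\|_{L^\infty}\lesssim\Theta\,tz_j^{1-\gamma}$. Let $\mathsf b(t)=\max_\pm\|B_{\pm,j}(t)\|_{L^\infty}$. By \eqref{B} and Lemmas \ref{l:mult} and \ref{l:comm},
$$
\Big(\e\partial_t+(\pm1+V)\partial_x-\frac{\e\pm i}{2t}\Big)B_{\pm,j}=O\Big(\frac{e^{-z_j/2}}t\,\mathsf b+\frac{\|\Omega_j\|_{L^\infty}}{tz_j}+\Theta z_j^{-\gamma}\Big).
$$
The term $\pm i/2t$ only changes the phase. The integral of $\e^{-1}t^{-1}e^{-z_j/2}$ over $z_j\ge4/\e$ is bounded. Since $\gamma<\frac12$, Gronwall's lemma for $t^{-1/2}\mathsf b$ gives $\mathsf b\lesssim\Theta\,tz_j^{-\gamma}$. By \eqref{equiv}, $\|h\|_{\X^\gamma}\lesssim\Theta$.

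\emph{Existence.} Since $\ell T_V=0$, we have $\mathcal K_0T_V=\mathcal KT_V$. So \eqref{lin} is a forward evolution problem, and the estimate above holds on each interval $(0,T]$. Suppose first that $V=0$ for $t\le t_0$. Then $h$ is explicit up to $t_0$. Afterwards, by Lemma \ref{l:algebra}, $H=\mathcal Rh$ has to solve
$$
\e\partial_tH+\partial_x\big((s+V)H\big)=\mathcal L(t)H+H_0(t)
$$
in $\mathcal C^{\gamma-1}\times C^\gamma\times C^\gamma$. Here the operator $\mathcal L$ and the given source $H_0$ are bounded in that space, locally uniformly in $t\ge t_0$. This system is solved by characteristics and Picard iteration, after replacing $\Omega$ by its primitive in $x$.

For general $V$, apply this to $V\mathbf 1_{t>t_0}$. The solutions are bounded in $\X^\gamma$, and each Fourier coefficient is locally Lipschitz in $(t,s)$, uniformly in $t_0$. By Lemma \ref{l:weak}, a subsequence converges to a solution of \eqref{lin} as $t_0\to0$.
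\end{proof}

\section{The quadratic interaction}\label{s:quad}

Only waves that have already grown interact efficiently, and only an output that has not yet grown is fully amplified. Accordingly, let $\mathcal S^\sharp$ be $\mathcal S$ with $\chi(tD/\e)$ replaced by $\chi(4tD)$, and let $\ell^\sharp$ be $\ell$ with $\chi(t'D)$ replaced by $\chi(32t'D)$. Define
$$
\mathcal Q(\zeta_1,\zeta_2)=G^{-1}\ell^\sharp N_2(\mathcal S^\sharp\zeta_1,\mathcal S^\sharp\zeta_2).
$$
The first step of the proof of Proposition \ref{p:linear} gives $\|\mathcal S-\mathcal S^\sharp\|\lesssim m(\frac12)$ and $\|\ell-\ell^\sharp\|\lesssim m(\frac1{32})^{-1}$. Together with \eqref{N1}, this yields, for small $\e$,
\begin{equation}\label{Q}
\|\mathcal Q(\zeta_1,\zeta_2)\|_\Z\lesssim\|\zeta_1\|_\Z\|\zeta_2\|_\Z,\qquad \|G^{-1}\ell N_2(\mathcal S\zeta,\mathcal S\zeta)-\mathcal Q(\zeta,\zeta)\|_\Z\le e^{-c/\e}\|\zeta\|_\Z^2 .
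\end{equation}
We extend $\mathcal Q$ bilinearly to complex functions. Because of the cutoffs,
\begin{equation}\label{support}
\mathcal Q(e^{ikx},e^{ik'x})=0\qquad\text{unless}\qquad 0<|k+k'|\le\tfrac14\min(|k|,|k'|).
\end{equation}
For $k,l>0$ and $r=l/k$, Lemma \ref{l:taylor} gives $2\mathcal Q(e^{i(k+l)x},e^{-ikx})=k\,q(r)e^{ilx}$, where
\begin{gather*}
q(r)=\frac{ir}{\e G}\int_0^\infty\chi(4z)\chi(4(1+r)z)\big(1-\chi(32rz)\big)\,\Xi(rz)\Pi_r(z)\,dz,\\
\Pi_r(z)=rM_{rz}(\Phi_r\overline\Phi)-\Phi_r\,\overline{M_z\Phi}-(1+r)\overline\Phi\,M_{(1+r)z}\Phi_r,\qquad \Phi=\Phi(z),\quad \Phi_r=\Phi((1+r)z).
\end{gather*}
We need to know that $q$ does not vanish. Its limiting value will be a multiple of the following integral.

\begin{lemma}\label{l:positive}
Let $\Sigma=e^{-2z}\big(|P/Q|^{1/2}\phi_1K_z\phi_1+|Q/P|^{1/2}\phi_2K_z\phi_2\big)$. Then
$$
\mathcal I=\int_{z_*}^\infty\Xi_0\Sigma(z)\,dz>0 .
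$$
\end{lemma}

\begin{proof}
Put $\tau=2z>1$. Direct integration gives
$$
K_z\phi_1=\frac{\tau+1-e^{-\tau}}\tau\cosh zs-s\sinh zs,\qquad zK_z\phi_2=\frac{\tau+1+e^{-\tau}}\tau\sinh zs-s\cosh zs .
$$
Therefore
$$
\Sigma=\frac{2e^{-\tau}\big((\tau-1)H_1+H_2\big)}{\tau^2\sqrt{(\tau-1)^2-e^{-2\tau}}},\qquad
\begin{aligned}H_1&=(\tau+1)\cosh\tau s-\tau s\sinh\tau s,\\ H_2&=2e^{-\tau}-e^{-2\tau}\cosh\tau s .\end{aligned}
$$
As $\Sigma$ is even in $s$, we have $\Xi_0\Sigma=2\int_0^1w\Sigma\,ds$ with $w=(1-3s^2)/(1+s^2)^3$. On $[0,1]$ the function $w$ decreases to $-\frac14$, and its integral is $\frac14$. So every $H$ satisfies
\begin{equation}\label{wH}
\int_0^1wH\,ds\ge\frac12\min_{[0,1]}H-\frac14\int_0^1H\,ds .
\end{equation}
Since $e^{-\tau}\le H_2\le2e^{-\tau}$, the contribution of $H_2$ is nonnegative.

The derivative of $H_1$ has the sign of $\tanh\tau s-s$, so $H_1$ first increases and then decreases. Its minimum is attained at an endpoint and is at least $\min(\tau+1,\cosh\tau)$. Also $\int_0^1H_1=2\tau^{-1}\sinh\tau-e^{-\tau}$. By \eqref{wH},
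$$
\mathcal I\ge\int_{2z_*}^\infty\varsigma(\tau)\frac{e^{-\tau}}{\tau^2}H_3(\tau)\,d\tau,\qquad H_3=\min(\tau+1,\cosh\tau)-\frac{\sinh\tau}\tau,\quad \varsigma=\Big(1-\frac{e^{-2\tau}}{(\tau-1)^2}\Big)^{-1/2}.
$$
The function $H_3$ is positive on $[1,2]$. For $\tau\ge2$ it equals $\tau+1-\tau^{-1}\sinh\tau$, which is concave and changes sign at a single point $\tau_0$. As $\varsigma$ is decreasing, $\varsigma H_3\ge\varsigma(\tau_0)H_3$. Hence
$$
\mathcal I\ge\varsigma(\tau_0)\int_2^\infty\Big(\frac{(\tau+1)e^{-\tau}}{\tau^2}-\frac1{2\tau^3}\Big)d\tau=\varsigma(\tau_0)\Big(\frac1{2e^2}-\frac1{16}\Big),
$$
and this is positive because $e^2<8$.
\end{proof}

\begin{lemma}\label{l:q}
There exists $\sigma_0>0$ such that, for all small $\e$ and all $r\in[\sigma_0\e/4,2\sigma_0\e]$,
$$
|q(r)|\ge c,\qquad |q'(r)|+|q''(r)|\lesssim1 .
$$
\end{lemma}

\begin{proof}
The integral is restricted to $z\le1/(16r)$. The upper bound then follows from Lemmas \ref{l:large} and \ref{l:dich} and the differential equations for $\Phi$ and $\Xi$.

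For the lower bound, write $r=\sigma\e$. We first let $\e\to0$ with $\sigma_0$ fixed. By \eqref{airy} and Lemma \ref{l:large},
$$
\|\Phi\|_W\|\Phi_r\|_W\le C\jp z^3\big(1+|z-z_*|^{-1/2}+|(1+r)z-z_*|^{-1/2}\big),
$$
and by Lemma \ref{l:dich}, $G^{-1}\|\Xi(rz)\|\le Ce^{-c\sigma z}$. The integrands are thus uniformly integrable. We may discard the terms of $\Pi_r$ with a factor $r$ or $\e$, and replace $G^{-1}\Xi(rz)$ by $2e^{-\sigma z}\Xi_0$. We may also remove the cutoffs, because $\Phi\to0$ on compact subsets of $[0,z_*)$. This gives
$$
\frac{q(r)}{i\sigma}=-2\int_0^\infty e^{-\sigma z}\,\Xi_0\big(\Phi_rK_z\overline\Phi+\overline\Phi K_{(1+r)z}\Phi_r\big)\,dz+o(1).
$$

The functional $\Xi_0$ is bounded on $L^\infty$, and $K_z$ has norm at most $2/z$ there. So the new integrand is $O(z^{-2})$ for $z\ge1$, uniformly in $\sigma$. The complement of $[z_*+Z^{-1},Z]$ therefore contributes $O(Z^{-1/2})+o(1)$. On that interval, \eqref{mode} gives $\Phi_r=\Phi+O_Z(\sigma)$. Moreover, by \eqref{late} and the Riemann--Lebesgue lemma,
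$$
2\re(\overline\Phi K_z\Phi)=2(\alpha^+)^2\phi_1K_z\phi_1+2(\beta^+)^2\phi_2K_z\phi_2
$$
converges weakly to $\Sigma$. We conclude that
$$
\limsup_{\e\to0}\ \sup_{\sigma_0/4\le\sigma\le2\sigma_0}\Big|\frac{q(\sigma\e)}{i\sigma}+2\mathcal I\Big|\le CZ^{-1/2}+C_Z\sigma_0 .
$$
We choose $Z$ large and then $\sigma_0$ small, and apply Lemma \ref{l:positive}.
\end{proof}

We now construct a zero of $\mathcal Q$ at which the derivative is onto. Choose $j_0$ with $\sigma_0\e/2<2^{-j_0}\le\sigma_0\e$, let $k_j=2^{j+j_0}$, and define
$$
\zeta_0=\sum_{j\ge0}\frac{2\cos k_jx}{k_j},\qquad \mathcal B\xi=2\re\sum_{j\ge0}e^{ik_jx}\,q(D/k_j)^{-1}\Delta_j\xi .
$$

\begin{prop}\label{p:inverse}
We have $\|\zeta_0\|_\Z\le C$ and $\|\mathcal B\xi\|_\Z\lesssim\|\xi\|_\Z$. Moreover,
$$
\mathcal Q(\zeta_0,\zeta_0)=0,\qquad 2\mathcal Q(\zeta_0,\mathcal B\xi)=\xi\quad\text{for all }\xi\in\Z .
$$
\end{prop}

\begin{proof}
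The $j$-th term of $\mathcal B\xi$ has frequencies $k_j+l$ with $l/k_j\in[\sigma_0\e/4,2\sigma_0\e]$. By Lemmas \ref{l:mult} and \ref{l:q}, its size is $\lesssim2^{-j}\|\xi\|_\Z\lesssim k_j^{-1}\|\xi\|_\Z$. This gives the bound on $\mathcal B$, and the one on $\zeta_0$ is clear.

By the argument of Lemma \ref{l:weak}, $\mathcal Q$ can be computed term by term. By \eqref{support}, no two frequencies of $\zeta_0$ interact, and $k_j+l$ interacts only with $-k_j$. By the definition of $q$, the latter interactions add up to $\Delta_j\xi$. Their conjugates give the negative frequencies of $\xi$.
\end{proof}

\section{Proof of Theorems \ref{t:main} and \ref{t:model}}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{t:model}]
Let $\delta=G^{-1/2}$, which is exponentially small in $1/\e$, and let $\kappa_\e=\delta^2$. Since $\mathcal K=\mathcal S\ell+\mathcal K_0$, the equation $h=\mathcal KN(h)$ follows from
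\begin{equation}\label{system}
h=\mathcal S\zeta+\mathcal K_0N(h),\qquad \zeta=\ell N(h).
\end{equation}
We look for a solution of the form
$$
\zeta=\delta(\zeta_0+\mathcal B\xi),\qquad h=\mathcal S\zeta+g,
$$
with $(\xi,g)$ in the convex set
$$
\mathcal D=\big\{\|\xi\|_\Z\le\e^{n_0},\quad \|g\|_{\X^{1/4}}\le\delta^{0.99},\quad \|g\|_{\X^{-3/4}}\le\delta^{1.9}\big\}.
$$
Here $n_0$ is a large constant, and the Fourier coefficients of $g$ are continuous in $(t,s)$. We give $\mathcal D$ the topology of locally uniform convergence of all Fourier coefficients. It is then a closed subset of a Fr\'echet space.

For $(\xi,g)\in\mathcal D$ and small $\e$ we have $\|h\|_{\X^{1/4}}\le2\delta^{0.99}$. Let $V=V(h)$. By Propositions \ref{p:nonlinear} and \ref{p:linear}, there is a unique $\tilde h\in\X^{1/4}$ with
$$
\tilde h=\mathcal S\zeta+\mathcal K_0\big(N(h)+T_Vh-T_V\tilde h\big).
$$
We define
$$
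\tilde g=\tilde h-\mathcal S\zeta,\qquad \tilde\xi=\xi+\zeta-\ell N(h).
$$
A fixed point of $(\xi,g)\mapsto(\tilde\xi,\tilde g)$ solves \eqref{system}.

We claim that this map sends $\mathcal D$ into itself. By \eqref{N2} and Proposition \ref{p:linear},
$$
\|\tilde h\|_{\X^{1/4}}+\|\tilde g\|_{\X^{1/4}}\lesssim\delta+\delta^{1.98}.
$$
By \eqref{N1} and \eqref{Tbound}, the argument of $\mathcal K_0$ is $\lesssim\delta^{1.98}$ in $\Y^{-3/4}$, so $\|\tilde g\|_{\X^{-3/4}}\lesssim\delta^{1.98}$. Thus $\tilde g$ satisfies both bounds when $\e$ is small.

For $\tilde\xi$ we interpolate:
$$
\|g\|_{\X^{1/8}}\le\|g\|_{\X^{1/4}}^{7/8}\|g\|_{\X^{-3/4}}^{1/8}\le\delta^{1.1}.
$$
Estimate \eqref{N1} with $\gamma=\frac18$ then gives $\|N(h)-N_2(\mathcal S\zeta,\mathcal S\zeta)\|_{\Y^{-7/8}}\lesssim\delta^{2.1}$. We apply $\ell$ and use $G\delta^2=1$, \eqref{Q} and Proposition \ref{p:inverse}. The result is
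$$
\ell N(h)=\xi+\mathcal Q(\mathcal B\xi,\mathcal B\xi)+O(e^{-c/\e})\qquad\text{in }\Z .
$$
Hence $\|\tilde\xi\|_\Z\le C\e^{-C}(\e^{2n_0}+\delta+e^{-c/\e})$, with $C$ independent of $n_0$. This is at most $\e^{n_0}$ if we fix $n_0>C$ and take $\e$ small. The claim is proved.

Each Fourier coefficient of $\tilde g$ is locally bounded and Lipschitz in $(t,s)$, uniformly over $\mathcal D$. So the image of the map is relatively compact. The map is continuous by Lemma \ref{l:weak} and the uniqueness in Proposition \ref{p:linear}. The Schauder--Tychonoff theorem gives a fixed point, and hence a solution $h=\mathcal KN(h)$ of \eqref{main} for all $t>0$.

By \eqref{embed},
$$
|h|+|h_s|+t|h_x|\le C\delta^{0.99}\,t .
$$
In particular $Y_s\ge t/2$. By \eqref{level} and Lemma \ref{l:elliptic}, $h_t$ is bounded. So $Y$ defines a function $\rho$ with $\rho=\rho^\circ$ for $|y|\ge2t$, whose first derivatives are $O(1/t)$. Lemma \ref{l:elliptic}, scaled back, gives the required bounds on $v$. Thus $(\rho,v)$ is a regular solution of \eqref{norm}.

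The function $\mathcal B\xi$ contains none of the frequencies $k_j$. So the Fourier coefficient of $\zeta=\ell N(h)$ at $k_j$ is $\delta/k_j\neq0$. This coefficient depends only on the values of $h$ for $t\le2/k_j$, and $N(0)=0$. Therefore $h$ does not vanish identically on any interval $(0,T)$. Since $h$ is continuous and has zero mean in $x$, its translates in $x$ give a continuum of distinct solutions with the same datum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix $\e$ as in Theorem \ref{t:model}. For vectors $u_0$ and $\mathbf g$, set
$$
\mathbf m=f_1''u_0+f_2''\mathbf g,\qquad \mathbf e=f_1'\Big(\frac{\lambda'}\lambda u_0+\lambda f_1'\mathbf g\Big),
$$
with all functions evaluated at $S_0$. The determinant of the scalar coefficients is
$$
f_1'\Big(\lambda f_1'f_1''-\frac{\lambda'}\lambda f_2''\Big)=-\lambda^{-4}(\lambda_1'\lambda_2-\lambda_1\lambda_2')(\lambda_1\lambda_1'\lambda_2''+\lambda_2\lambda_2'\lambda_1''),
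$$
which is nonzero by \eqref{ND}. So there is a pair $(u_0,\mathbf g)$ for which $\mathbf m=(-1,\e)$ and $\mathbf e=(2,2\e)$. These two vectors are independent, so this $\mathbf g$ is not zero. System \eqref{BL} is invariant under rotations and under $(t,u,\mathbf g)\mapsto(t/\nu,\nu u,\nu\mathbf g)$ for $\nu>0$. After choosing the axes and the unit of time, we may thus assume that this $\mathbf g$ is the given one.

Let $\mathbf c(S)=f_1'(S)u_0+f_2'(S)\mathbf g$. Write
$$
S=S_0+a\rho,\qquad u=u_0+\frac{a\,v}{f_1'(S_0)},
$$
where $\rho$ and $v$ are functions of the time $\e at$ and the position $(x,y)-t\,\mathbf c(S_0)$. For locally Lipschitz $S$, system \eqref{BL} becomes \eqref{norm} with
\begin{gather*}
\varphi=\frac{f_1'(S)}{f_1'(S_0)},\qquad \mu=\frac{\lambda(S_0)}{\lambda(S)},\qquad (b,\e d)=\frac{\mathbf c(S)-\mathbf c(S_0)}a,\\
\mathbf E=\frac{\lambda(S_0)f_1'(S_0)}a\Big[\big(f_1(S)-f_1(S_0)\big)\mathbf g-\Big(\frac1{\lambda(S)}-\frac1{\lambda(S_0)}\Big)u_0\Big].
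\end{gather*}
As $a\to0$, these converge in $C^2(I)$ to $1$, $1$, $\rho\,\mathbf m$ and $\rho\,\mathbf e$, that is, to \eqref{model}. Theorem \ref{t:model} therefore applies for all small $a$. Its solutions and the rarefaction wave give regular solutions of \eqref{BL} with the Riemann datum $S^\circ=S_0+a\sgn y$, $u^\circ=u_0+av^\circ/f_1'(S_0)$.
\end{proof}

\end{document}
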